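# Controlled Yang–Mills heat flow and blow-up in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Yang–Mills heat flow on a bounded domain of $\mathbb R^d$ with a Dirichlet boundary control. For every $d\ge2$ and every compact gauge group, we prove that any smooth connection can be steered, smoothly and in arbitrarily short time, onto any given trajectory of the flow, up to gauge. No symmetry or smallness is assumed. In particular, boundary control prevents blow-up for every datum, and reproduces any given blow-up from every datum, including in the supercritical dimensions. The same controllability holds on a flat torus with a force supported in an arbitrarily thin slab. The proof sweeps the domain with a large sign-changing abelian field. Although this field is strongly unstable, a Darboux identity yields a uniformly bounded right inverse for the linearized flow.

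*Keywords.* Yang–Mills heat flow, boundary control, small-time global controllability, blow-up, return method, Darboux transformation.

## 1. Introduction

The Yang–Mills heat flow deforms a connection along the negative gradient of the $L^2$ energy of its curvature. On closed manifolds it is globally smooth in dimensions two and three, by Råde [Ra]. In dimension four, Struwe [St] constructed weak solutions and Waldron [Wa] excluded finite-time singularities.

In dimensions $d\ge5$ the energy is supercritical and singularities occur; see Naito [Na] and Grotowski [Gr]. Weinkove [We] found explicit self-similar examples. Their stability under equivariant perturbations was proved by Donninger and Schörkhuber [DS] for $d=5$; see also [GS]. Thus blow-up cannot be regarded as an exceptional event.

The control of geometric heat flows has mostly been studied for harmonic maps. Liu [Li] used an external field, and Coron and Xiang [CX] proved small-time controllability between homotopic harmonic maps from a circle. Xiang [Xi] then asked whether a boundary control can prevent or create blow-up. For one-corotational maps from the disk to the sphere, that paper prevents blow-up for data below explicit profiles and creates it from nonnegative data. It also suggests studying these questions for other equations.

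For scalar heat equations the answer depends on the nonlinearity. Fernández-Cara and Zuazua [FZ] found nonlinearities of growth $|u|\log^p(1+|u|)$, $p>2$, for which no control prevents blow-up of certain data. Lü and Wang [LW] recently proved small-time global controllability of $u_t=u_{xx}+u^3$. The proofs in [Xi] and [LW] use comparison principles for a scalar equation in one space variable.

> *Can a boundary control decide the fate of every solution of a supercritical geometric flow, without symmetry?*

We show that the answer is yes for the Yang–Mills heat flow. To our knowledge, no controllability theorem for this flow was previously available.

Let $G$ be a compact Lie group, realized as a group of unitary matrices, with Lie algebra $\mathfrak g$. A *connection* is a smooth $\mathfrak g$-valued one-form $A=A_j\,dx_j$. Repeated indices are summed, and
$$
D^A_j=\partial_j+[A_j,\cdot\,],\qquad F_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j],\qquad (D_A^*F_A)_j=-D^A_iF_{ij}.
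$$
A *gauge transformation* is a smooth $G$-valued map $g$. It acts by $g\cdot A=gAg^{-1}-dg\,g^{-1}$.

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded smooth domain. The controlled flow is
$$
\begin{cases}
\partial_tA=-D_A^*F_A&\text{in }(0,T)\times\Omega,\\
A_{\tan}=b&\text{on }(0,T)\times\partial\Omega,\\
A(0)=A^0 .
\end{cases}\tag{1.1}
$$
The tangential trace $b$ is the *Dirichlet boundary control*. Given $A^0$ and $b$, there is at most one smooth solution (Lemma A.1). A *trajectory* is any smooth solution of the first equation in (1.1).

We recall the basic example of blow-up.

**Theorem 1.1** (Weinkove [We]). *Let $5\le d\le9$ and $G=SO(d)$. There are $c_1,c_2>0$ such that, for every $T_*$,*
$$
(A_j)^{kl}(t,x)=-\frac{\delta_{jk}x_l-\delta_{jl}x_k}{c_1|x|^2+c_2(T_*-t)}
$$
*is a trajectory on $\mathbb R^d$ for $t<T_*$. Its curvature at the origin blows up like $(T_*-t)^{-1}$.*

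### 1.1. Every datum can be steered onto every trajectory

Our main result is the following.

**Theorem 1.2.** *Let $d\ge2$, let $G$ be compact, and let $T>0$. Let $A^0$ be a connection on $\overline\Omega$ and let $A^\sharp$ be a trajectory on $[0,T]\times\overline\Omega$. There exist a smooth control $b$ and a gauge transformation $g$ on $\overline\Omega$ such that (1.1) has a smooth solution on $[0,T]\times\overline\Omega$, and*
$$
A(t)=g\cdot A^\sharp(t)\qquad\forall t\in[T/2,T].
$$

The gauge transformation cannot be omitted in general. For $G=U(1)$, the flow preserves $\partial_jA_j$ pointwise, whatever the control.

**The major difficulty.** The datum may be about to blow up far from the boundary. The control must therefore act almost instantly, through exponentially large fields. A large Yang–Mills field is itself unstable, with a growth rate comparable to its curvature [NO]. Standard Carleman estimates around such a field lose a doubly exponential factor. The system also has no comparison principle from which to build a barrier.

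**The abelian sweeping strategy.** We use Coron's return method [Co]. The reference trajectory is an explicit abelian solution whose front crosses the domain and then withdraws. Abelian connections solve a linear equation, as do the geodesic-valued maps used in [CX].

The main new ingredient is an estimate for the unstable components that is uniform in the strength of the field and in all frequencies (Proposition 4.1). It holds because the field changes sign in a suitable way. With this estimate, the advancing front erases the nonabelian part of the datum, and the retreating front leaves a new one behind.

### 1.2. Boundary controls preventing or producing blow-up

**Corollary 1.3.** *Let $A^0$ be any connection on $\overline\Omega$ and let $T>0$.*

1. *There is a smooth control for which the solution is smooth on $[0,\infty)\times\overline\Omega$, and is flat and stationary for $t\ge T$. Neither finite-time blow-up nor infinite-time concentration occurs.*
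2. *Let $T_*>T$, and let $A^\sharp$ be a trajectory on $[0,T_*)\times\overline\Omega$ that blows up at $T_*$. There is a control for which the solution is smooth on $[0,T_*)$ and equals a fixed gauge transform of $A^\sharp$ on $[T,T_*)$.*

*In particular, if $5\le d\le9$ and $G=SO(d)$, every datum can be made to blow up at any prescribed time $T_*>0$, at exactly one prescribed interior point, by a control that is smooth on $[0,T_*]\times\partial\Omega$.*

*Proof.* Apply Theorem 1.2 and continue by $g\cdot A^\sharp$, with $A^\sharp=0$ in the first case. For the last assertion, use a translate of the solution in Theorem 1.1. ∎

### 1.3. Controls supported in a thin slab

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $\omega=J_\omega\times\mathbb T^{d-1}$, where $J_\omega$ is any nonempty open arc.

**Theorem 1.4.** *Let $T>0$, let $A^0$ be a connection on $\mathbb T^d$, and let $A^\sharp$ be a trajectory on $[0,T]\times\mathbb T^d$. There exist a force $f\in C_c^\infty((0,T)\times\omega)$, a gauge transformation $g$, and a smooth solution of*
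$$
\partial_tA=-D_A^*F_A+f,\qquad A(0)=A^0,
$$
*such that $A(t)=g\cdot A^\sharp(t)$ for all $t\in[T/2,T]$.*

**Remark 1.5.** The proofs use a planar front, a flat metric and a trivial bundle. They do not cover curved manifolds or arbitrary control regions, and we do not estimate the cost of the controls.

**Organization of the paper.** Section 2 describes the strategy and states the sweeping proposition. Section 3 constructs the front and proves that it damps the stable components. Section 4 treats the unstable components. Section 5 solves the nonlinear problem and proves Theorems 1.2 and 1.4. Appendix A contains the uniqueness, stability and local controllability statements.

## 2. The abelian sweeping strategy

We work on $\mathbb T^d$ until the end of Section 5. After a translation, $\omega$ contains $\{\operatorname{dist}(x_1,\mathbb Z)\le2r\}$ for some $r\in(0,1/4)$. Put
$$
\mathcal H=H^d(\mathbb T^{d-1}),\qquad \mathcal B=L^2(\mathbb T_{x_1};\mathcal H).
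$$
The space $\mathcal H$ is an algebra and embeds in $L^\infty$.

**The background gauge.** For a smooth path of connections, set $\mathcal E(A)=\partial_tA+D_A^*F_A$. If $\lambda$ is $\mathfrak g$-valued and $\partial_tg=g\lambda$, then
$$
\mathcal E(g\cdot A)=g\bigl(\mathcal E(A)-D^A\lambda\bigr)g^{-1}.\tag{2.1}
$$
Given a reference path $\bar A$, with covariant derivative $\bar D$ and curvature $\bar F$, define
$$
\begin{aligned}
(\mathcal Lw)_j&=\partial_tw_j-\bar D_i\bar D_iw_j-2[w_i,\bar F_{ij}],\\
\mathcal N(w)_j&=2[w_i,\bar D_iw_j]-[w_i,\bar D_jw_i]+[w_i,[w_i,w_j]].
\end{aligned}
$$
Expanding the curvature of $A=\bar A+w$ and using $\bar D_i\bar D_j-\bar D_j\bar D_i=[\bar F_{ij},\cdot\,]$ gives
$$
\mathcal E(A)-D^A(\bar D_iw_i)=\mathcal E(\bar A)+\mathcal Lw-\mathcal N(w).\tag{2.2}
$$
These identities reduce the flow to a semilinear parabolic system. This is the device of DeTurck and Donaldson; see [St].

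A smooth path $A$ on $[0,\tau]$ is a *controlled flow* if $\mathcal E(A)\in C_c^\infty((0,\tau)\times\omega)$. More generally, it is *admissible* if $\mathcal E(A)-D^A\lambda$ is supported in $[0,\tau]\times\omega$ for some smooth $\lambda$.

**Definition 2.1.** We write $A^-\leadsto A^+$ if there are controlled flows $A^n$ on $[0,\tau_n]$ and gauge transformations $g_n$ such that
$$
\tau_n\to0,\qquad A^n(0)=A^-,\qquad g_n\cdot A^n(\tau_n)\to A^+\ \text{ in }\mathcal B .
$$

This relation is gauge invariant in each argument. By Lemma A.3, it is transitive, it is closed under weak limits of $A^+$, and admissible paths suffice to establish it.

**Neutral and charged components.** Fix a maximal abelian subalgebra $\mathfrak t\subset\mathfrak g$ and an element $\mathsf H\in\mathfrak t$ whose centralizer is $\mathfrak t$. Let $\Pi$ be the orthogonal projection onto $\mathfrak t$. We call $\Pi w$ the *neutral* part of $w$, and $w'=w-\Pi w$ its *charged* part. On the complexification of $\mathfrak t^\perp$, the map $[\mathsf H,\cdot\,]$ is unitarily diagonalizable, with eigenvalues $i\mu$, $\mu\in\mathbb R\setminus\{0\}$.

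**Proposition 2.2** (One sweep). *Suppose that $\Pi A^-=\Pi A^+$ and that $A^+_j$ is neutral for every $j\ge3$. Then $A^-\leadsto A^+$.*

**The reference field and its three polarizations.** Cut the torus open, so that $x_1\in(1,2)$. For small $\varepsilon>0$, introduce the fast variables
$$
z=\frac{x_1}{\varepsilon},\qquad s=\frac t{\varepsilon^2}-\ell\in[-\ell,\ell],\qquad \ell=\frac2{\delta\varepsilon},
$$
where $\delta$ is fixed in Lemma 3.1. The physical duration is $4\varepsilon/\delta$. If $\psi_s=\psi_{zz}$, then
$$
\bar A=\varepsilon^{-1}\psi_z(s,z)\,\mathsf H\,dx_2\tag{2.3}
$$
satisfies $\mathcal E(\bar A)=0$. For this reference path, put $\mathcal P=\varepsilon^2\mathcal L$ and $D=\varepsilon\bar D$.

Expand $w$ in Fourier series in $(x_2,\dots,x_d)$ and in eigenvectors of $[\mathsf H,\cdot\,]$. On one mode, $\varepsilon\partial_2$ acts as $ik$ and $-\varepsilon^2\sum_{j\ge3}\partial_j^2$ acts as $\zeta^2$. Since $\varepsilon^2\bar F_{12}=\psi_{zz}\mathsf H$, the operator $\mathcal P$ acts on a charged mode as
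$$
P_\sigma=\partial_s-\partial_z^2+a^2+\zeta^2-2\sigma a_z,\qquad a=k+\mu\psi_z.\tag{2.4}
$$
Here $\sigma=\pm1$ for the *planar* components $(w_1\pm iw_2)/\sqrt2$, and $\sigma=0$ for the *transverse* components $w_j$, $j\ge3$. For a scalar mode,
$$
|Dw|^2=|w_z|^2+(a^2+\zeta^2)|w|^2 .
$$
On neutral components, $\mathcal P$ is the heat operator $\partial_s-\varepsilon^2\Delta$.

If $a_z$ is constant, the bottom of the spectrum of $-\partial_z^2+a^2$ is $|a_z|$. Thus a strong field damps the transverse components, while one planar component can grow at the rate $|a_z|-\zeta^2$. This is the Nielsen–Olesen instability [NO].

The proof now has three steps.

- *Step 1.* Choose $\psi$ so that the field is negligible at both ends of the time interval, and large and oscillating in the middle.
- *Step 2.* Construct a uniformly bounded right inverse of $\mathcal P$. The sweep is so short that the nonlinearity is then perturbative. This proves Proposition 2.2.
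- *Step 3.* Join two sweeps by an abelian control. Remove the restriction on the transverse components by rapidly varying gauge transformations.

## 3. A sign-changing abelian front

From now on $\varepsilon$ is sufficiently small. Implicit constants never depend on $\varepsilon$, $k$ or $\zeta$. The number $\mu$ ranges over a finite set of nonzero reals that is symmetric about zero.

### 3.1. Construction of the front

Let $I=(1/\varepsilon,2/\varepsilon)$, $\hat I=(-20/\varepsilon,20/\varepsilon)$ and $Q=[-\ell,\ell]\times I$. With $\nu=\delta^2\varepsilon$, define
$$
\Phi=\xi+i\alpha=\frac{(1+i)z+2is+i\nu z^2/4}{1-i\nu s}-\frac12\log(1-i\nu s),\qquad
\psi=\operatorname{Re}e^\Phi=e^\xi\cos\alpha .
$$
The front is the curve $\{\xi=0\}$.

**Lemma 3.1.** *One has $\psi_s=\psi_{zz}$. For a small absolute constant $\delta>0$, the following properties hold.*

1. *On $[-\ell,\ell]\times\hat I$, one has $|\Phi_z-(1+i)|+|\Phi_s-2i|\le1/10$, and the second and third derivatives of $\Phi$ are $O(\varepsilon)$. For each $s$, the range of $\xi(s,\cdot)$ on $\hat I$ contains $[-10/\varepsilon,10/\varepsilon]$.*
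2. *On $Q$, one has $\xi\le-1/\varepsilon$ for $|s|\ge3\ell/4$, and $\xi\ge1/(2\varepsilon)$ for $|s|\le\ell/8$.*
3. *On $Q\cap\{|\xi|\le1/(4\varepsilon)\}$, one has $-\operatorname{sgn}(s)\,\xi_s\ge\delta$.*

*Proof.* Differentiation gives
$$
\Phi_z=\frac{1+i+i\nu z/2}{1-i\nu s},\qquad \Phi_s=\Phi_z^2+\Phi_{zz}.
$$
Hence $e^\Phi$ solves the heat equation. The derivative bounds follow from $|\nu s|\le2\delta$ and $|\nu z|\le20\delta^2$.

In the variables $x_1=\varepsilon z$ and $\tau=\delta\varepsilon s\in[-2,2]$,
$$
\varepsilon\xi=\frac{x_1-2\tau^2-\delta\tau x_1-\delta^3\tau x_1^2/4}{1+\delta^2\tau^2}-\frac\varepsilon4\log(1+\delta^2\tau^2)=x_1-2\tau^2+O(\delta),
$$
with an error that is $O(\delta)$ in $C^1$. This gives the range of $\xi$ and property 2. On the set in property 3, one has $|\tau|\ge1/2$ and $\xi_s=\delta(-4\tau+O(\delta))$. ∎

In particular,
$$
a_s=a_{zz},\qquad |a-k|+|a_z|+|a_s|\lesssim e^\xi.\tag{3.1}
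$$
For $|s|\ge3\ell/4$, the field $\bar A$ and all its derivatives are exponentially small on $I$.

### 3.2. Damping of the transverse components

For a constant $\xi_0\ge1$, fixed in the next lemma, set
$$
\rho=\max(1,e^{\xi-\xi_0}),\qquad \theta=\min(1,e^{\xi/2}).
$$
Then $e^\xi$ is comparable to $\theta^2\rho$.

**Lemma 3.2.** *If $\xi_0$ is large enough, then for all $s$, all real $n$ with $|n|\le2$, and all $w\in H_0^1(I)$,*
$$
\int_{\{\xi\ge\xi_0\}}\rho^{2n}|w|^2\,dz\le\frac1{60}\int_I\rho^{2n}|Dw|^2\,dz.\tag{3.2}
$$

*Proof.* Extend $w$ by zero. The weight varies by a factor at most $e^5$ on a unit interval. It therefore suffices to prove
$$
60e^5\int_J|w|^2\le\int_J\bigl(|w_z|^2+a^2|w|^2\bigr)
$$
for all $w\in H^1(J)$ and all unit intervals $J\subset\hat I$ on which $\xi\ge\xi_0$.

Suppose this fails along a sequence of parameters and intervals $J_m=z_m+[0,1]$, with $\xi_m:=\xi(s_m,z_m)\to\infty$. Then $\varepsilon_m\to0$. Translate $J_m$ to $[0,1]$ and normalize $w_m$ in $L^2$. The sequence is bounded in $H^1$, so a subsequence converges uniformly to a nonzero function. Consequently, $a_m$ is bounded in $L^2$ on some fixed subinterval, and $e^{-\xi_m}\partial_za_m\to0$ there in distributions.

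By Lemma 3.1, however, a subsequence of $e^{-\xi_m}\partial_za_m$ converges uniformly to $\mu\operatorname{Re}(p^2e^{i\alpha_*+pz})$, with $\alpha_*\in\mathbb R$ and $p\notin\mathbb R$. This function vanishes on no interval, a contradiction. ∎

We have $|(\rho^{2n})_s|+|(\rho^{2n})_z|\le5\rho^{2n}\mathbf 1_{\{\xi\ge\xi_0\}}$, and
$$
\tfrac52|w|^2+5|w||w_z|\le15|w|^2+\tfrac12|w_z|^2 .
$$
Integration by parts and (3.2) therefore give, for either sign and for $w$ vanishing on $\partial I$,
$$
\pm\frac12\frac d{ds}\int\rho^{2n}|w|^2+\frac14\int\rho^{2n}|Dw|^2
\le\operatorname{Re}\int\rho^{2n}\bar w\,\bigl(\pm w_s-w_{zz}+(a^2+\zeta^2)w\bigr).\tag{3.3}
$$

We write $\|\cdot\|_{p,q}$ for the norm of $L^p_sL^q_z(Q)$, abbreviate $\|\cdot\|=\|\cdot\|_{2,2}$, and write $|\cdot|_2$ for the norm of $L^2(I)$. Define
$$
E_n(w)=\|\rho^nw\|_{\infty,2}+\|\rho^nDw\|+\|\theta\rho^nw\|.
$$

**Lemma 3.3.** *Let $w\in H^1_sL^2_z\cap L^2_s(H^2\cap H_0^1)(I)$. For $n=0,1,2$,*
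$$
E_n(w)^2\lesssim|w(-\ell)|_2^2+\iint_Q\rho^{2n}|P_0w|\,|w|.\tag{3.4}
$$
*Moreover,*
$$
\|Dw\|_{\infty,2}\lesssim|Dw(-\ell)|_2+\|P_0w\|+E_1(w).\tag{3.5}
$$

*Proof.* Let $K^2$ be the right-hand side of (3.4). Since $\rho=1$ at $s=-\ell$, estimate (3.3) bounds the first two terms of $E_n$ by $CK$. Estimate (3.2) bounds the third on $\{\xi\ge\xi_0\}$.

On the remaining region, $\theta^2\rho^{2n}\lesssim\operatorname{sech}\xi$. Let $\beta$ be a bounded primitive of $\operatorname{sech}$, evaluated at $\xi$. Then
$$
\frac d{ds}\int\beta|w|^2=\int\beta'\xi_s|w|^2+2\operatorname{Re}\int\beta\,\bar wP_0w-2\int\beta|Dw|^2-2\operatorname{Re}\int\beta'\xi_z\bar ww_z .
$$
Integrate separately over $s<0$ and $s>0$. By Lemma 3.1(3),
$$
\delta\|\sqrt{\beta'}\,w\|^2\lesssim K^2+K\|\sqrt{\beta'}\,w\|+\ell e^{-1/(4\varepsilon)}K^2,
$$
where the last term accounts for $\{|\xi|>1/(4\varepsilon)\}$. This proves (3.4).

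For (3.5), multiply $P_0w$ by $\bar w_s$ and integrate. The time dependence of $a$ contributes the term $\iint aa_s|w|^2$. By (3.1), its absolute value is at most $C\|Dw\|\,\|\theta\rho w\|$. ∎

## 4. The unstable components and the linearized sweep

### 4.1. A uniform estimate for the adjoint

Let $P_\sigma^*$ denote (2.4) with $\partial_s$ replaced by $-\partial_s$.

**Proposition 4.1.** *For $\sigma=\pm1$ and every $v\in C_c^\infty([-\ell,\ell)\times I)$,*
$$
\|\theta\rho^{-1}v\|\lesssim\|\rho^{-3/2}P_\sigma^*v\|.\tag{4.1}
$$

The proof combines two classical devices. The first is the Darboux transformation of the heat equation [MS], which here reflects gauge invariance. Its stationary version is used in [DS] to remove a symmetry eigenvalue. The second is the coercivity of the twisted gradient $e^{-S}\nabla e^S$ when the Hessian of $S$ has a large negative direction, familiar from the Witten Laplacian [Wi].

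*Proof.* Replacing $(k,\mu)$ by $(-k,-\mu)$, we may assume $\sigma=1$. We may also take $v$ real, and we extend it by zero to $\hat I$. Put
$$
q=P_1^*v,\qquad K=\|\rho^{-3/2}q\|,\qquad M^2=\iint e^\xi\rho^{-3}v^2 .
$$
We must prove $M\lesssim K$.

*Step 1. Reduction to a first-order system.* Let $h=v_z+av$. Direct differentiation, using $a_s=a_{zz}$, gives
$$
P_0^*h=q_z+aq,\qquad v_s+(a_z-\zeta^2)v=-q-h_z+ah.\tag{4.2}
$$
Thus $h$ solves the *stable* adjoint equation.

Apply (3.3) to $h$, with the minus sign and $n=-3/2$. The boundary term at $s=-\ell$ is nonnegative. After integrating $q_z$ by parts and using (3.2), we obtain
$$
\int_{-\ell}^{\ell}N(s)^2\,ds\lesssim K^2,\qquad N(s):=|\rho^{-3/2}Dh(s)|_2.\tag{4.3}
$$
Let $z_*=z_*(s)\in\hat I$ be the zero of $\xi(s,\cdot)$. By (3.2), $|h|\lesssim N$ at some point of $\{\xi_0\le\xi\le\xi_0+1\}$. Integrating $h_z$ from that point gives, for each fixed $R$,
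$$
|h(s,z)|\le C_R(1+|z-z_*|)^{1/2}N(s)\qquad\text{on }\{\xi\le R\}.\tag{4.4}
$$

Now define, with $\nabla=(\partial_s,\partial_z)$,
$$
S=kz-\zeta^2s+\mu\psi,\qquad \nabla_Sv=\nabla v+v\nabla S .
$$
Then $S_z=a$ and $S_s=a_z-\zeta^2$. By (4.2), $\nabla_Sv=(-q-h_z+ah,\,h)$. Hence (3.2), (4.3) and (4.4) yield
$$
\|\mathbf 1_{\{\xi\ge-1\}}\rho^{-3/2}\nabla_Sv\|\lesssim K.\tag{4.5}
$$

*Step 2. The strong-field region.* We claim that every real Lipschitz function $V$, compactly supported in the interior of $Q$, satisfies
$$
\iint e^\xi V^2\lesssim\|\nabla_SV\|^2+\|V\|^2.\tag{4.6}
$$
First, let $\mathbf y$ be a bounded vector field with bounded divergence. Then
$$
\Bigl|\iint(\mathbf y\cdot\nabla S)V^2\Bigr|
=\Bigl|\iint V\,\mathbf y\cdot\nabla_SV+\tfrac12(\operatorname{div}\mathbf y)V^2\Bigr|
\lesssim\|\nabla_SV\|^2+\|V\|^2.\tag{4.7}
$$

By Lemma 3.1(1), the real-linear map $d\Phi:\mathbb R^2\to\mathbb C$ is uniformly invertible. Fix $c_\mu\in\{1,i\}$ with $c_\mu^2=-\operatorname{sgn}\mu$. Define a real vector field $\mathbf e$ by
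$$
d\Phi(\mathbf e)=c_\mu e^{-i\alpha/2}.
$$
It is bounded together with its first two derivatives. Moreover,
$$
\nabla^2S(\mathbf e,\mathbf e)=\mu\operatorname{Re}\Bigl(e^\Phi\bigl(d\Phi(\mathbf e)^2+\nabla^2\Phi(\mathbf e,\mathbf e)\bigr)\Bigr)\le-\frac{|\mu|}2e^\xi .
$$
This is where the oscillation of the field is used. Keeping only the cross term in the square and integrating by parts, we find
$$
\|\mathbf e\cdot\nabla_SV\|^2\ge\iint(\mathbf e\cdot\nabla S)\,\mathbf e\cdot\nabla(V^2)
=-\iint\bigl(\nabla^2S(\mathbf e,\mathbf e)+\mathbf y\cdot\nabla S\bigr)V^2,
$$
where $\mathbf y=(\mathbf e\cdot\nabla)\mathbf e+(\operatorname{div}\mathbf e)\mathbf e$. Together with (4.7), this proves (4.6).

Fix a smooth function $\eta$, with $0\le\eta\le1$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. The function $V=\eta(\xi)\rho^{-3/2}v$ vanishes near $s=-\ell$, by Lemma 3.1(2). Estimates (4.5) and (4.6) give
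$$
\iint_{\{\xi\ge0\}}e^\xi\rho^{-3}v^2\lesssim K^2+\iint_{\{\xi\ge-1\}}\rho^{-3}v^2 .
$$
The last integral can be absorbed where $\xi$ exceeds a large fixed constant $\xi_1$. Therefore
$$
M^2\lesssim K^2+\iint_{\{\xi\le\xi_1\}}e^\xi v^2.\tag{4.8}
$$

*Step 3. The front and the weak-field region.* We show that, for each $\kappa>0$ and every $s$,
$$
\int_{\{\xi\le\xi_1\}}e^\xi v^2\,dz\le\kappa\int e^\xi\rho^{-3}v^2\,dz+C_\kappa N(s)^2,\tag{4.9}
$$
provided $\varepsilon$ is small in terms of $\kappa$. Fix $s$, and let $z$ satisfy $\xi(s,z)\le\xi_1$. For such $z$, one has $e^\xi\lesssim e^{-0.9(z_*-z)}$. The equation $v_z+S_zv=h$ gives, for every $y$,
$$
v(z)=e^{S(y)-S(z)}v(y)+\int_y^ze^{S(z')-S(z)}h(z')\,dz'.\tag{4.10}
$$

Suppose first that $k\ge1/4$. Take $y$ to be the left endpoint of $\hat I$, where $v=0$. Since $\psi$ is bounded on $\{\xi\le\xi_1\}$, the kernel is at most $Ce^{-(z-z')/4}$. By (4.4), $|v(z)|\lesssim(1+|z-z_*|)^{1/2}N$. This gives (4.9).

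Suppose next that $k<1/4$. We now integrate from a deep minimum of $\mu\psi$. Let $R$ be a large constant. Since $0.9\le\alpha_z\le1.1$, the interval $[z_*+R,z_*+R+10]$ contains a unit interval $J$ on which $\mu\cos\alpha\le-|\mu|/2$. On $J$ one has $\xi_1<0.9R\le\xi\le2R$. Thus, for $y\in J$,
$$
S(y)-S(z)\le\frac{y-z}4-\frac{|\mu|}2e^{0.9R}+C .
$$
For $z\le z'\le y$, one has $S(z')-S(z)\le(z'-z)/4+C_R$. Inserting these bounds and (4.4) into (4.10) gives
$$
|v(z)|\le e^{(z_*-z)/4}\Bigl(C\exp\bigl(\tfrac R4-\tfrac{|\mu|}2e^{0.9R}\bigr)|v(y)|+C_RN\Bigr),
$$
where $C$ does not depend on $R$. Square this inequality, multiply by $e^{\xi(s,z)}$, and integrate in $z$ and in $y\in J$. The $z$ integral is uniformly bounded because $0.9>1/2$. Also,
$$
\int_Jv^2\lesssim e^{4R}\int e^\xi\rho^{-3}v^2 .
$$
We obtain (4.9) with $\kappa=C\exp(5R-|\mu|e^{0.9R})$, which is as small as we wish.

Finally, fix $\kappa$ small, integrate (4.9) in $s$, and use (4.3) and (4.8). This gives $M\lesssim K$. ∎

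### 4.2. A uniformly bounded right inverse

Fix $\chi\in C_c^\infty(1,2)$, with $0\le\chi\le1$ and $\chi=1$ on $[1+r,2-r]$. We evaluate it at $x_1=\varepsilon z$. Let $Q_0$ be the part of $Q$ where $1+r<x_1<2-r$.

**Lemma 4.2.** *Let $\sigma=\pm1$. There is a linear operator $\mathcal R$ such that $P_\sigma\mathcal Rf=f$ on $Q_0$, the function $\mathcal Rf$ vanishes at $s=-\ell$ and near $\partial I$, and*
$$
\|\mathcal Rf\|+E_1(\mathcal Rf)+\|D\mathcal Rf\|_{\infty,2}\lesssim\|\theta^{-1}\rho f\|.\tag{4.11}
$$

*Proof.* Put $K=\|\theta^{-1}\rho f\|$. By (4.1), the functional $P_\sigma^*v\mapsto\iint fv$ is well defined and bounded by $CK\|\rho^{-3/2}P_\sigma^*v\|$. The Riesz theorem gives a function $u$, depending linearly on $f$, such that
$$
\|\rho^{3/2}u\|\lesssim K,\qquad \iint uP_\sigma^*v=\iint fv\quad\forall v\in C_c^\infty([-\ell,\ell)\times I).
$$
Thus $P_\sigma u=f$ with zero initial value. For fixed parameters the coefficients are bounded. By local parabolic regularity, $\chi u$ lies in the class of Lemma 3.3.

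For $j=1,2$,
$$
P_0(\chi^ju)=\chi^j(f+2\sigma a_zu)-2(\chi^j)_zu_z-(\chi^j)_{zz}u .
$$
We have $|a_z|\lesssim\rho$ and $\chi u_z=(\chi u)_z-\chi_zu$. With $j=1$, estimate (3.4) gives $E_1(\chi u)^2\lesssim K^2+KE_1(\chi u)$, so $E_1(\chi u)\lesssim K$. With $j=2$, it follows that
$$
E_1(\chi^2u)+\|P_0(\chi^2u)\|\lesssim K .
$$
By (3.5), the function $\mathcal Rf=\chi^2u$ satisfies (4.11). ∎

We now return to one-forms. All norms in $(s,z)$ are henceforth taken with values in $\mathcal H$. Let $X$ be the Banach space of one-forms $w\in C_sL^2_z\cap L^\infty_sH_0^1(I)$ with finite norm
$$
\|w\|_X=\|w\|_{\infty,2}+\|Dw\|+\|Dw\|_{\infty,2}+E_1(w').
$$
Only the charged part carries a weight. For sources, we use
$$
\|f\|_Y=\|f\|_{1,2}+\|\rho f\|.
$$

The scalar estimates pass to these norms by summing squares over the modes. For the $L^1_s$ and $L^\infty_s$ norms, this uses Minkowski's inequality. Since $\mathcal P$ is real, we take real parts at the end. In particular, (4.11) holds for planar charged one-forms.

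**Proposition 4.3.** *There is a linear operator $\mathcal S$ such that*
$$
\mathcal P\mathcal Sf=f\ \text{ on }Q_0,\qquad \mathcal Sf(-\ell)=0,\qquad \|\mathcal Sf\|_X\lesssim\|f\|_Y .
$$

*Proof.* For neutral components, solve the Dirichlet problem on $I$. The two standard energy estimates for the heat equation give the bound.

For transverse charged components, solve the Dirichlet problem for $P_0$. Splitting $Q$ along $\xi=0$ gives
$$
\iint\rho^2|f||w|\le\|f\|_{1,2}\|w\|_{\infty,2}+\|\rho f\|\,\|\theta\rho w\|.
$$
The bound follows from Lemma 3.3.

For $\sigma=\pm1$, first solve $P_0u=\mathbf 1_{\{\xi<0\}}f$ with zero initial and boundary values. Since $\rho=1$ on the support of this source, Lemma 3.3 gives
$$
E_2(u)+\|Du\|_{\infty,2}\lesssim\|f\|_Y .
$$
Set
$$
\tilde f=\mathbf 1_{\{\xi\ge0\}}f+2\sigma a_zu,\qquad \mathcal Sf=u+\mathcal R\tilde f .
$$
Then $P_\sigma\mathcal Sf=f$ on $Q_0$. As $|a_z|\lesssim\theta^2\rho$, we have $\|\theta^{-1}\rho\tilde f\|\lesssim\|\rho f\|+\|\theta\rho^2u\|$. Lemma 4.2 completes the proof. ∎

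### 4.3. The linearized sweep

Let $A^\pm$ be as in Proposition 2.2. Constants may now depend on these two connections. Put
$$
W^-=\chi\,\bigl(A^--\bar A|_{s=-\ell}\bigr),\qquad W^+=\chi A^+ .
$$
Both forms are bounded in every $C^m$ norm in the physical variables. Hence
$$
|W^\pm|_2\lesssim\varepsilon^{-1/2},\qquad |\varepsilon\nabla_xW^\pm|_2\lesssim\varepsilon^{1/2},\qquad |\varepsilon^2\Delta W^\pm|_2\lesssim\varepsilon^{3/2}.\tag{4.12}
$$

**Proposition 4.4.** *There are $w_{\rm li}\in X$ and $s_*\in[3\ell/4,\ell]$ such that $\mathcal Pw_{\rm li}=0$ on $Q_0$, and*
$$
w_{\rm li}(-\ell)=W^-,\qquad \|w_{\rm li}\|_X\lesssim\varepsilon^{-1/2},\qquad |w_{\rm li}(s_*)-W^+|_2\lesssim1 .
$$

*Proof.* We treat the three groups of components separately, keeping the notation $W^\pm$ for each.

*Neutral components.* Solve the Dirichlet heat equation with datum $W^-$. The $X$ bound follows from (4.12). The solution stays within $2\ell\,|\varepsilon^2\Delta W^-|_2\lesssim\varepsilon^{1/2}$ of $W^-$. Since $\Pi A^-=\Pi A^+$, the difference $W^--W^+$ is exponentially small.

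*Transverse charged components.* Here $W^+=0$. Solve the Dirichlet problem $P_0w=0$ with datum $W^-$. Lemma 3.3 gives the $X$ bound. The norm $|w(s)|_2$ is nonincreasing. On $|s|\le\ell/8$ it decays at an exponential rate at least $1$, by Lemma 3.1(2) and (3.2). It is therefore exponentially small for $s\ge\ell/8$.

*Planar charged components.* With $\eta$ as in Section 4.1, define
$$
u=(1-\eta(\xi))\,W^-\ \text{ for }s\le0,\qquad u=(1-\eta(\xi))\,W^+\ \text{ for }s\ge0 .
$$
This form is smooth, because it vanishes for $|s|\le\ell/8$. It equals $W^\pm$ for $\pm s\ge3\ell/4$.

Write $\mathcal Pu=f_1+f_2$, where $f_1=-(1-\eta)\varepsilon^2\Delta W^\pm$. Every term of $f_2$ contains a derivative of $\eta$ or of $\psi$, so
$$
\|f_2(s,z)\|_{\mathcal H}\lesssim e^\xi\,\mathbf 1_{\{\xi\le0\}} .
$$
On the support of $u$ one has $\rho=1$. Using (4.12) and $\iint_{\{\xi\le0\}}e^\xi\lesssim\ell$, we get
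$$
\|u\|_X+\|\theta^{-1}\rho f_2\|\lesssim\varepsilon^{-1/2},\qquad \|f_1\|_Y\lesssim\varepsilon^{1/2}.
$$
Set $w_{\rm li}=u-\mathcal Sf_1-\mathcal Rf_2$. It solves the equation, has the required initial value, and satisfies the $X$ bound.

The first term of (4.11) gives the space-time bound $\|\mathcal Rf_2\|^2\lesssim\varepsilon^{-1}$. Since $\ell$ is comparable to $\varepsilon^{-1}$, there is $s_*\in[3\ell/4,\ell]$ with $|\mathcal Rf_2(s_*)|_2\lesssim1$. This proves the last estimate. ∎

## 5. The nonlinear sweep and the proofs of Theorems 1.2 and 1.4

### 5.1. The exact nonlinear evolution

*Proof of Proposition 2.2.* The one-dimensional inequality $\|w\|_{L^\infty_z}^2\le2|w|_2|w_z|_2$, together with $|\rho_z|\le2\theta\rho$, gives
$$
\|w\|_{\infty,\infty}+\|w\|_{4,\infty}+\|\rho w'\|_{4,\infty}\lesssim\|w\|_X .
$$
By Hölder's inequality in $s$,
$$
\|w\|_{2,\infty}+\|\rho w'\|_{2,\infty}\lesssim\varepsilon^{-1/4}\|w\|_X .
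$$

The algebra $\mathfrak t$ is abelian and $D$ commutes with $\Pi$. Hence $[u,Dw]=[u',Dw]+[\Pi u,Dw']$, and the weight can always be placed on a charged factor:
$$
\begin{aligned}
\|[u,Dw]\|_Y&\lesssim\|u\|_{2,\infty}\|Dw\|+\|\rho u'\|_{2,\infty}\|Dw\|_{\infty,2}+\|u\|_{\infty,\infty}\|\rho Dw'\|\\
&\lesssim\varepsilon^{-1/4}\|u\|_X\|w\|_X .
\end{aligned}
$$
Each cubic term also contains a charged factor. Estimate that factor, with its weight, in $L^\infty_sL^2_z$. Estimate the other two in $L^2_sL^\infty_z$ for the first part of the $Y$ norm, and in $L^4_sL^\infty_z$ for the second. This gives
$$
\|[u,[v,w]]\|_Y\lesssim\varepsilon^{-1/2}\|u\|_X\|v\|_X\|w\|_X .
$$

When $\varepsilon^2\mathcal N(w)$ is written in terms of $D$, its quadratic part carries a factor $\varepsilon$ and its cubic part a factor $\varepsilon^2$. On the ball $\|w-w_{\rm li}\|_X\le\varepsilon^{-1/2}$, we therefore have
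$$
\|\varepsilon^2\mathcal N(w)\|_Y\lesssim\varepsilon^{-1/4},\qquad
\|\varepsilon^2\mathcal N(w)-\varepsilon^2\mathcal N(\tilde w)\|_Y\lesssim\varepsilon^{1/4}\|w-\tilde w\|_X .
$$
By Proposition 4.3, the map $w\mapsto w_{\rm li}+\mathcal S(\varepsilon^2\mathcal N(w))$ is a contraction of this ball. Its fixed point satisfies
$$
\mathcal Lw=\mathcal N(w)\ \text{ on }Q_0,\qquad w(-\ell)=W^-,\qquad |w(s_*)-W^+|_2\lesssim\varepsilon^{-1/4}.\tag{5.1}
$$

For fixed $\varepsilon$, the form $w$ is bounded and its gradient is square integrable. It thus solves a linear heat system with bounded lower-order coefficients. Local $L^p$ and Schauder estimates show that $w$ is smooth on $Q_0\times\mathbb T^{d-1}$, including the initial time.

Choose $\chi_0\in C_c^\infty(1+r,2-r)$ with $\chi_0=1$ on $[1+2r,2-2r]$. Let $t_*=\varepsilon^2(s_*+\ell)$. On $[0,t_*]\times\mathbb T^d$, define
$$
A=\chi_0(\bar A+w)+(1-\chi_0)\Bigl(\bigl(1-\tfrac t{t_*}\bigr)A^-+\tfrac t{t_*}A^+\Bigr).
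$$
By (2.2) and (5.1), this path is admissible, with $\lambda=\chi_0\bar D_iw_i$. It starts at $A^-$. Since $dx_1=\varepsilon\,dz$,
$$
\|A(t_*)-A^+\|_{\mathcal B}\lesssim\varepsilon^{1/2}\varepsilon^{-1/4}=\varepsilon^{1/4},\qquad t_*\le4\varepsilon/\delta .
$$
Letting $\varepsilon\to0$ and using Lemma A.3 proves $A^-\leadsto A^+$. ∎

### 5.2. Removal of the restrictions on the target

**Proposition 5.1.** *For all connections $A^-,A^+$ on $\mathbb T^d$, one has $A^-\leadsto A^+$.*

*Proof.* *Step 1. Both connections are neutral.* Take $\bar A=0$, so that $\mathcal L=\partial_t-\Delta$. Given $\tau>0$, Lemma A.4(1) provides a smooth $y$ that goes from $A^--A^+$ to $0$ in time $\tau$, with $\mathcal Ly$ supported in $\omega$. Since $\mathcal N$ vanishes on neutral forms, the path $\Pi y+e^{t\Delta}A^+$ is admissible. It ends at $e^{\tau\Delta}A^+$, which tends to $A^+$ as $\tau\to0$.

*Step 2. The transverse components of $A^+$ are neutral.* Proposition 2.2, Step 1, and Proposition 2.2 again give
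$$
A^-\leadsto\Pi A^-\leadsto\Pi A^+\leadsto A^+ .
$$

*Step 3. The general case.* Let $e_1,\dots,e_p$ be a basis of $\mathfrak g$. By the maximal torus theorem, there are elements $g_m$ of the identity component of $G$ with $g_me_mg_m^{-1}\in\mathfrak t$.

Choose smooth functions $\beta_m$ on $\mathbb T$, of mean one, supported in pairwise disjoint closed arcs. Choose a smooth loop $\gamma:\mathbb T\to G$ equal to $g_m$ on the $m$-th arc. Write $A^+_j=\sum_mc_{jm}e_m$, and define
$$
B^n_j=A_j^+\quad(j=1,2),\qquad B^n_j=\sum_m\beta_m(nx_1)\,c_{jm}\,e_m\quad(j\ge3).
$$
Then $B^n\rightharpoonup A^+$ in $\mathcal B$.

The gauge transformation $\gamma(nx_1)$ depends only on $x_1$. It therefore acts on the components $j\ge3$ by conjugation, and makes those of $B^n$ neutral. By Step 2 and gauge invariance, $A^-\leadsto B^n$ for every $n$. Lemma A.3 gives $A^-\leadsto A^+$. ∎

### 5.3. Proofs of Theorems 1.2 and 1.4

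For Theorem 1.2, use a translation and the scaling $A\mapsto cA(c^2t,cx)$ to arrange $\overline\Omega\subset(1/4,3/4)^d$. Take $\omega=(-1/8,1/8)\times\mathbb T^{d-1}$. Extend $A^0$ and $A^\sharp$ smoothly to the torus, in any way. Then $\mathcal E(A^\sharp)=0$ on $\overline\Omega$. For Theorem 1.4 no preparation is needed, and $\mathcal E(A^\sharp)=0$ everywhere.

In both cases, let $c_*$ be the constant of Lemma A.4(2) for $\bar A=A^\sharp$. By Proposition 5.1, $A^0\leadsto A^\sharp(0)$. Since $A^\sharp$ is continuous in time, there are $t_0\le T/4$, a controlled flow $A$ on $[0,t_0]$ starting at $A^0$, and a gauge transformation $g_0$ such that
$$
\|g_0\cdot A(t_0)-A^\sharp(t_0)\|_{\mathcal B}\le c_* .
$$
Apply Lemma A.4(2) to this difference. It gives a smooth solution of $\mathcal Lw=\mathcal N(w)+f$ on $[t_0,T]$, with $f\in C_c^\infty((t_0,T/2)\times\omega)$ and $w=0$ for $t\ge T/2$.

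Solve $\partial_tg=g\,\bar D_iw_i$ with $g(t_0)=g_0^{-1}$, and continue $A$ by $g\cdot(A^\sharp+w)$. By (2.1) and (2.2),
$$
\mathcal E(A)=g\bigl(\mathcal E(A^\sharp)+f\bigr)g^{-1}\qquad\text{on }[t_0,T].
$$
For $t\ge T/2$, the map $g$ does not depend on time and $A=g\cdot A^\sharp$.

The two pieces agree at $t_0$. Near that time, both solve the unforced equation: on $\mathbb T^d$ for Theorem 1.4, and on $\overline\Omega$ for Theorem 1.2. Hence all their time derivatives agree there, and the junction is smooth.

This proves Theorem 1.4. For Theorem 1.2, restrict $A$ to $\overline\Omega$, where the force vanishes, and set $b=A_{\tan}$. ∎

## Appendix A. Uniqueness, stability and local controllability

The arguments in this appendix are standard. We include them to fix the function spaces and the regularity of the controls.

### A.1. Uniqueness for the boundary problem

**Lemma A.1.** *Problem (1.1) has at most one smooth solution on $[0,T]\times\overline\Omega$.*

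*Proof.* Let $A,\tilde A$ be two solutions. Put $u=A-\tilde A$ and $\Psi=F_A-F_{\tilde A}$. With $D_A$ the exterior covariant derivative,
$$
\partial_tu=-D_A^*\Psi+O(|u|),\qquad D_Au=\Psi+O(|u|).
$$
Since $u_{\tan}=0$, integration by parts produces no boundary term. In $L^2(\Omega)$,
$$
\tfrac12\tfrac d{dt}\|u\|^2\le-\|\Psi\|^2+C\|\Psi\|\|u\|+C\|u\|^2\le C'\|u\|^2 .
$$
Gronwall's inequality gives $u=0$. ∎

### A.2. Stability of controlled flows

Let $\bar A$ be any fixed smooth path on $[0,T]\times\mathbb T^d$. Constants may depend on it. On a subinterval of $[0,T]$, set
$$
\|w\|_Z=\|w\|_{L^3_tL^\infty_{x_1}\mathcal H}+\|\nabla_xw\|_{L^{3/2}_t\mathcal B}.
$$
The operator $\mathcal L$ is the heat operator plus smooth lower-order terms. Its evolution operator $U(t,t')$ is bounded on $\mathcal B$ and smoothing for $t>t'$. Moreover,
$$
(t-t')^{1/2}\|\nabla_xU(t,t')y\|_{\mathcal B}+(t-t')^{1/4}\|U(t,t')y\|_{L^\infty_{x_1}\mathcal H}\le C\|y\|_{\mathcal B}.\tag{A.1}
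$$
Duhamel's formula and Hölder's inequality give
$$
\begin{aligned}
\|w\|_Z+\|w\|_{L^\infty_t\mathcal B}&\le C\bigl(\|w(t_0)\|_{\mathcal B}+\|\mathcal Lw\|_{L^1_t\mathcal B}\bigr),\\
\|\mathcal N(w)\|_{L^1_t\mathcal B}&\le C\bigl(\|w\|_Z^2+\|w\|_Z^3\bigr).
\end{aligned}\tag{A.2}
$$

Let $w$ be a smooth solution of $\mathcal Lw=\mathcal N(w)+f$, with $f$ smooth. The Gagliardo–Nirenberg product estimates give, for every $m\ge1$,
$$
\tfrac d{dt}\|w\|_{H^m}^2\le C_m\bigl(1+\|w\|_{L^\infty}^2\bigr)\|w\|_{H^m}^2+\|f\|_{H^m}^2.\tag{A.3}
$$
Thus $w$ continues smoothly as long as its $Z$ norm remains finite.

**Lemma A.2.** *There are $c,C>0$ with the following property. Let $y$ be smooth on $[t_0,t_1]\times\mathbb T^d$, where $[t_0,t_1]\subset[0,T]$, and suppose $\|y\|_Z\le c$. Then the problem*
$$
\mathcal Lw=\mathcal N(w)+\mathcal Ly,\qquad w(t_0)=y(t_0),
$$
*has a smooth solution on $[t_0,t_1]$, and $\|w-y\|_Z+\|w-y\|_{L^\infty_t\mathcal B}\le C\|y\|_Z^2$.*

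*Proof.* Apply (A.2) to $w-y$ on compact subintervals of the maximal interval of existence. A continuity argument in the final time gives the bound. Estimate (A.3) then gives existence up to $t_1$. ∎

**Lemma A.3.** *Let $\bar A$ be admissible on $[0,\tau]$, and let $B^n$ be connections with $B^n\rightharpoonup\bar A(0)$ in $\mathcal B$. For large $n$, there are controlled flows $A^n$ on $[0,\tau]$ and gauge transformations $g_n$ such that $A^n(0)=B^n$ and $g_n\cdot A^n(\tau)\to\bar A(\tau)$ in $\mathcal B$. Consequently:*

1. *admissible paths may be used in Definition 2.1;*
2. *the relation $\leadsto$ is transitive;*
3. *if $A^-\leadsto B^n$ for all $n$, and $B^n$ converges weakly in $\mathcal B$ to a connection $A^+$, then $A^-\leadsto A^+$.*

*Proof.* By (2.1), we may assume that $\mathcal E(\bar A)$ itself is supported in $[0,\tau]\times\omega$. Choose $\beta_n\in C_c^\infty(0,\tau)$ with $\beta_n\to1$ in $L^1$, and solve
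$$
\mathcal Ly_n=(\beta_n-1)\mathcal E(\bar A),\qquad y_n(0)=B^n-\bar A(0).
$$
For $t>0$, the operator $U(t,0)$ is compact from $\mathcal B$ to every Sobolev space. Dominated convergence, (A.1) and (A.2) therefore give $\|y_n\|_Z+\|y_n(\tau)\|_{\mathcal B}\to0$.

Let $w_n$ be given by Lemma A.2. By (2.1) and (2.2), a time-dependent gauge transform of $\bar A+w_n$ is a controlled flow starting at $B^n$. Since $w_n(\tau)\to0$ in $\mathcal B$, the first assertion follows.

Property 1 is the case $B^n=\bar A(0)$. For property 2, fix a flow realizing the second relation to the desired accuracy. Apply the first assertion to the gauge-transformed endpoints of flows realizing the first relation. Undo these gauge transformations and concatenate. The junction is smooth because both forces vanish near it.

For property 3, reach from $A^-$, in time at most $1/n$ and up to gauge, a connection within $1/n$ of $B^n$. These connections also converge weakly to $A^+$. Now apply the first assertion with $\bar A$ the unforced flow from $A^+$, on an arbitrarily short interval, and concatenate as before. ∎

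### A.3. Local controllability with smooth forces

We use the null controllability theorem of Fursikov and Imanuvilov [FI] in the following form; see [DZZ] for systems. Let $\omega_0\subset\mathbb T^d$ be a nonempty open set. On any subinterval of $[0,T]$ of length $\tau$, the system $\mathcal Ly=\mathbf 1_{\omega_0}f$ can be driven from $y_0\in L^2$ to zero with
$$
\|f\|_{L^2}\le e^{C/\tau}\|y_0\|_{L^2}.
$$
All components are controlled here. The statement follows by summing the scalar Carleman estimates and absorbing the lower-order terms.

**Lemma A.4.** *Let $w_0$ be smooth.*

1. *On any interval $[t_0,t_0+\tau]\subset[0,T]$, there is a smooth $y$ with $y(t_0)=w_0$ and $y(t_0+\tau)=0$, such that $\mathcal Ly$ is supported in the middle third of the interval and in a fixed compact subset of $\omega$. Moreover, $\|\mathcal Ly\|_{C^m}\le C_me^{K/\tau}\|w_0\|_{\mathcal B}$ for every $m$, with $K$ independent of $m$.*
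2. *There is $c_*>0$ with the following property. If $t_0\le T/4$ and $\|w_0\|_{\mathcal B}\le c_*$, then for some $f\in C_c^\infty((t_0,T/2)\times\omega)$ the solution of $\mathcal Lw=\mathcal N(w)+f$, $w(t_0)=w_0$, is smooth on $[t_0,T]$ and vanishes on $[T/2,T]$.*

*Proof.* (1) Fix $\omega_0\Subset\omega$ and $\varphi\in C_c^\infty(\omega)$ with $\varphi=1$ near $\overline{\omega_0}$. Let $y^0$ be the free linear solution with datum $w_0$. Let $y^1$ be the solution driven to zero by a control acting in $\omega_0$ during the middle third of the interval. Let $\beta(t)$ be a cutoff at scale $\tau$, equal to $1$ on the first third and to $0$ on the last. Set
$$
y=(1-\varphi)y^1+\varphi\beta y^0,\qquad\text{so that}\qquad \mathcal Ly=[\mathcal L,\varphi](\beta y^0-y^1)+\varphi\beta'y^0 .
$$
The function $y^1$ solves the homogeneous equation outside $\omega_0$. Interior estimates there, and the smoothing estimates for $y^0$, lose only powers of $\tau^{-1}$. These are absorbed by taking $K=C+1$.

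(2) We iterate in time, in the manner of [LR, LTT]. Let $\tau_n=T/(8n^2)$ and $t_n=t_0+\tau_1+\dots+\tau_n$. Then $t_\infty:=\lim t_n<T/2$.

On $[t_{n-1},t_n]$, use the force from part 1 for the datum $w(t_{n-1})$. Put $m_n=\|w(t_{n-1})\|_{\mathcal B}$. By (A.2), the linear solution has $Z$ norm at most $e^{Cn^2}m_n$. As long as this is small, Lemma A.2 gives
$$
m_{n+1}\le e^{C'n^2}m_n^2 .
$$
The series $\sum n^22^{-n}$ converges. Hence, for any fixed $\Lambda$, induction gives $m_n\le e^{-\Lambda2^n}$ if $c_*$ is small enough. Taking $\Lambda$ large ensures the smallness required at each step.

The forces tend to zero in every $C^m$ norm faster than any power of $\tau_n$. They therefore form a smooth force $f$, extended by zero after $t_\infty$. The $Z$ norm of $w$ on $[t_0,t_\infty)$ is finite, so $w$ is smooth through $t_\infty$, by (A.3). Finally, $w(t_\infty)=0$, and $w$ remains zero afterwards. ∎
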